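\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}

\title[Weighted restriction and pinned distances]
{Thin planes, weighted restriction estimates and the pinned Falconer problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact set in $\R^d$, $d\ge3$, of Hausdorff dimension greater
than $\frac d2+\frac1{2\lfloor d/2\rfloor+4}$ has a pinned distance set of
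positive Lebesgue measure. The previous threshold was
$\frac d2+\frac14-\frac1{8d+4}$. The proof rests on a weighted Fourier extension
estimate, obtained from iterated radial projections and the Loomis--Whitney
inequality. We also improve the lower bounds for the dimension of pinned
distance sets.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the pinned form of Falconer's distance set
problem in dimension three and higher. For a compact set $E\subset\R^d$ and a
point $x$, put
$$
\Delta(E):=\{|x-y|:x,y\in E\},\qquad \Delta_x(E):=\{|x-y|:y\in E\}.
$$
Falconer \cite{F} conjectured that $|\Delta(E)|>0$ whenever $\dim E>d/2$, where
$\dim$ is Hausdorff dimension. A proof was recently released by OpenAI
\cite{OAI}; see also \cite{BIY,ILLLR}. To our knowledge the following stronger
statement is open in every dimension.

\begin{conjecture}[Pinned Falconer]\label{conj}
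Let $d\ge2$ and let $E\subset\R^d$ be compact with $\dim E>d/2$. Then
$|\Delta_x(E)|>0$ for some $x\in E$.
\end{conjecture}

Peres and Schlag \cite{PS} proved this for $\dim E>\frac{d+1}2$. Liu \cite{L1}
showed that the approach of Mattila \cite{M}, Wolff \cite{W99} and Erdo\u gan
\cite{E} also yields pinned results. In this way Du, Guth, Ou, Wang, Wilson and
Zhang \cite{DGOWWZ} reached $1.8$ for $d=3$ and
$\frac d2+\frac14+\frac{d+1}{4(2d+1)(d-1)}$ for $d\ge4$. After the improvements
in \cite{DZ,DIOWZ}, the best known thresholds are $\frac54$ in the plane, by
Guth, Iosevich, Ou and Wang \cite{GIOW}, and $\frac d2+\frac14-\frac1{8d+4}$ for
$d\ge3$, by Du, Ou, Ren and Zhang \cite{DORZ}. All of these exceed $d/2$ by at
least $3/14$. In our main result the excess tends to zero with the dimension.

\begin{theorem}\label{main}
Let $d\ge3$ and let $E\subset\R^d$ be a compact set with
$$
\dim E>\alpha_d,\qquad \alpha_d:=
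\begin{cases}\frac d2+\frac1{d+3},& d\text{ odd},\\[2pt]
\frac d2+\frac1{d+4},& d\text{ even}.\end{cases}
$$
Then $|\Delta_x(E)|>0$ for some $x\in E$. In fact this holds for all $x\in E$
outside a set of dimension at most $\alpha_d$.
\end{theorem}

For $d=3,4,5$ the threshold drops from $\frac{12}7,\frac{20}9,\frac{30}{11}$ to
$\frac53,\frac{17}8,\frac{21}8$. Theorem \ref{main} does not settle Conjecture
\ref{conj}; the remaining gap is discussed in Subsection \ref{sec:gap}.
Throughout the paper
$$
m:=\lfloor d/2\rfloor+1,\qquad\text{so that}\qquad \alpha_d=\tfrac d2+\tfrac1{2m+2}.
$$
Below the threshold we obtain the following.

\begin{theorem}\label{dimthm}
Let $d\ge3$ and let $E\subset\R^d$ be compact with
$\frac d2<\dim E=\alpha\le\alpha_d$. Then
$$
\sup_{x\in E}\dim\Delta_x(E)\ge\frac{m+1}{m+2}\,(2\alpha-d+1).
$$
\end{theorem}

As $\alpha\downarrow d/2$ this is $\frac34$ for $d=3$, $\frac45$ for $d=4$, and
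$1-O(1/d)$ in general. The earlier bounds at this point were
$\frac{d+2}{2(d+1)}$ \cite{DORZ}, and $\frac23$ for $d=3,4$, due to Cs\"ornyei
and Stull \cite{CS}.

Both theorems follow from a weighted estimate for the extension operator of the
sphere, in which a few directions are removed at each point. Let $c_d$ be a
small constant depending on $d$, let $|x_0|=1$, and let $X,Y$ be the closed balls
of radius $c_d$ centered at $x_0$ and $0$. Fix $s\in(d/2,m)$ and set
$$
\kappa:=s-\frac{d-1}2,\qquad \theta:=\frac2{m+2},\qquad \beta:=s-\theta\kappa .
$$

\begin{theorem}\label{wt}
Let $\nu,\mu$ be nonzero measures on $X,Y$ of mass at most $1$ which give mass at
most $r^s$ to every $r$-ball and mass zero to every $m$-plane. There is a set
$G\subset X\times Y$ of positive $\nu\times\mu$ measure with the following
property. Let $1/\eta$ be a large integer and $n=\eta^{-2}$. There is $\delta>0$
such that for every large power $R$ of $4^n$ one can find a set $F_R$, a
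decomposition $\mu=\sum_K\mu_K$ into at most $R^\eta$ measures, and functions
$W_K:X\times S^{d-1}\to[0,1]$, satisfying:
\begin{enumerate}
\item[(i)] $F_R$ is a union of products of dyadic $R^{-\eta/2}$-cubes, and
$(\nu\times\mu)(F_R\cap G)\le R^{-\delta}$.
\item[(ii)] $W_K(x,\cdot)$ is supported in $\{\omega\cdot x_0\ge\frac12\}$, and
$|\partial_\omega^\alpha W_K|\lesssim_\alpha R^{|\alpha|/2}$.
\item[(iii)] Let $B_K$ be the set of $(x,y)\notin F_R$ such that $W_K(x,\cdot)$
is not identically $1$ on the $R^{-1/2+\delta}$-cap centered at
$\frac{x-y}{|x-y|}$. Then $\sum_K(\nu\times\mu_K)(B_K)\le R^{-2d\delta}$.
\item[(iv)] For $4^{-n}R\le r\le2R$ and $f\in L^2(S^{d-1})$,
$$
\int\Big|\int_{S^{d-1}}W_K(x,\omega)e^{irx\cdot\omega}f(\omega)\,d\omega\Big|^2d\nu(x)
\lesssim R^{-\beta+C\eta}\|f\|_2^2 .
$$
\end{enumerate}
\end{theorem}

The removal of bad directions by means of radial projections comes from
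\cite{GIOW}. The use of Ren's theorem \cite{Ren}, together with the removal of
pairs lying in a common plate, comes from \cite{DORZ}. We prove (iv) by passing
through a chain of scales adapted to the branching of $\nu$. This scheme was
developed in the plane by Liu \cite{L2} and by Gan, Liu and Wu \cite{GLW}, and
it has a predecessor in the work of Keleti and Shmerkin \cite{KS}. We use neither
decoupling nor the results of \cite{OAI}.

Compared with these works, the gain comes from a better count of the points on a
tube. Instead of testing one direction at a time, we test about $d/2$ directions
at once. The Loomis--Whitney inequality \cite{LW} shows that if the tubes in all
these directions are heavy, then the plane they span is far heavier. A
Kaufman-type argument \cite{Ka} excludes this as long as typical planes are thin.
Thin planes are produced by iterating Ren's theorem, an idea that appears in work
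of Bright, Ortiz and Zakharov \cite{BOZ}; we need a quantitative form with larger
exponents. Since $\mu$ may concentrate near planes, we first cut it into convex
pieces, and then work with boxes adapted to each piece.

The paper is organized as follows. Section \ref{sec:pre} collects the facts we
need about radial projections and derives Theorems \ref{main} and \ref{dimthm}
from Theorem \ref{wt}. The tube estimate is proved in Section \ref{sec:tubes},
and the convex pieces are constructed in Section \ref{sec:convex}. Section
\ref{sec:wt} contains the proof of Theorem \ref{wt}.

\medskip\noindent\textbf{List of notations.}
The parameters are chosen in the order $\eta,\Lambda,\e_1,\e_0,\delta$, with
$$
\delta\ll\e_0\ll\e_1\ll\eta\ll1,\qquad n=\eta^{-2},
$$
where $\Lambda$ is a large constant depending on $d$ and $\eta$. The letter $C$
denotes constants depending only on $d$ and $s$. Constants implicit in $\lesssim$
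may depend on all fixed data, but not on $R$, and $R$ is always large. A quantity
is \emph{negligible} if it is $O_A(R^{-A})$ for every $A$. We write $N_r$ for the
$r$-neighborhood and $\PP^l$ for real projective space.

\section{Preliminaries}\label{sec:pre}

\subsection{Radial projections}
Let $\pi_x$ be the radial projection from $x$. In $\PP^l$ it sends $y$ to the line
through $x$ and $y$, viewed as a point of $\PP^{l-1}$. A pair $(x,y)$ is
\emph{$(H,\sigma)$-light} for a measure $\lambda$ if
$$
(\pi_x\lambda)(B(\pi_xy,r))\le Hr^\sigma\qquad\text{for all }r>0 .
$$
For fixed $x$, the light $y$ with $\pi_xy$ in a given $r$-ball have mass at most
$H(2r)^\sigma$.

The following is \cite[Theorem 1.13]{Ren} in the case where the parameter $\e$
there equals $1$ and no plate is concentrated. It extends a planar theorem of
Orponen, Shmerkin and Wang \cite{OSW}.

\begin{theorem}[Ren]\label{ren}
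Let $1\le\tau\le l-1$ be integers and $\tau-1<\sigma'<t\le\tau$. There is $N$ such
that the following holds for $M\ge N$ and $r_0\le1$. Let $\lambda_1,\lambda_2$ be
measures of mass at most $1$ in the unit ball of $\R^l$, with $\sim1$-separated
supports and $\lambda_i(B(z,r))\lesssim r^t$. Suppose that the $r_0$-neighborhood
of every $\tau$-plane has $(\lambda_1+\lambda_2)$-mass less than $1/M$. Then there
is a set $B$ with $(\lambda_1\times\lambda_2)(B)\lesssim1/M$ such that
$$
\lambda_2\{y\in T:(x,y)\notin B\}\lesssim(M/r_0)^Nr^{\sigma'}
$$
for every $x$ in the support of $\lambda_1$ and every $r$-tube $T$ through $x$.
\end{theorem}

To pass to light pairs, suppose that $\lambda$ has mass at most $1$ and that
$\pi_x(\lambda|_U)$ gives mass at most $Ar^{\sigma'}$ to each $r$-ball. Then for
$0<\sigma<\sigma'$ and $H\ge1$,
\begin{equation}\label{convert}
\lambda\{y\in U:(x,y)\text{ is not $(H,\sigma)$-light for }\lambda\}\lesssim A/H .
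\end{equation}
Indeed, for each dyadic $r\le1$ the directions at which lightness fails at a radius
$\sim r$ are covered by $O(r^{-\sigma}/H)$ balls of radius $O(r)$, and
$\sum_rr^{\sigma'-\sigma}\lesssim1$.

\begin{corollary}\label{light}
Let $\nu,\mu$ be as in Theorem \ref{wt}.
\begin{enumerate}
\item[(a)] There are $H_0$ and $\sigma_0>m-1$ such that the set $G$ of pairs which
are $(H_0,\sigma_0)$-light for $\mu$ has positive $\nu\times\mu$ measure.
\item[(b)] For $m-2<\sigma<m-1$ there is $c>0$ such that the pairs which are not
$(H,\sigma)$-light for $\mu$ have $\nu\times\mu$ measure $\lesssim H^{-c}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Note that $m-1<s<m\le d-1$. For (a), use Theorem \ref{ren} with $\tau=m$, $t=s$ and
a large $M$. A suitable $r_0$ exists by compactness, since $m$-planes have mass
zero. For (b), take $\tau=t=m-1$. The $r_0$-neighborhood of a $\tau$-plane has mass
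$\lesssim r_0^{s-\tau}$, so $r_0$ can be a fixed negative power of $M$. In both cases
apply \eqref{convert}.
\end{proof}

\begin{lemma}\label{proj}
Let $1\le\tau\le l-1$ and $\tau-1<\sigma<t\le\tau$. There are $N_0\le N$ such that
the following holds for $M\ge N$ and $r_0\le1$. Let $\lambda$ be a measure on $\PP^l$
of mass at most $1$ with $\lambda(B(z,r))\le Mr^t$, and suppose that the
$r_0$-neighborhood of every projective $\tau$-plane has mass at most $M^{-N}$. Then,
outside a set of $\lambda\times\lambda$ measure at most $1/M$, every pair $(x,y)$
satisfies $\dist(x,y)\ge M^{-N_0}$ and is $((M/r_0)^N,\sigma)$-light for the
restriction of $\lambda$ to $\{\dist(x,\cdot)\ge M^{-N_0}\}$.
\end{lemma}

\begin{proof}
Take $N_0=3/t$. Pairs at distance less than $M^{-N_0}$ have measure at most $M^{-2}$.
Cover the other pairs by $M^{O(1)}$ products of two balls whose radius is a small
multiple of their distance $D$. Place two such balls in an affine chart of bounded
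distortion, dilate by about $1/D$, and divide $\lambda$ by $M$. Theorem \ref{ren}
applies with some $\sigma'\in(\sigma,t)$, with $r_0$ reduced by a constant factor, and
with $M^A$ in place of $M$, provided $N>A$. For a large constant $A$ the exceptional
sets have total measure at most $M^{-2}$. Off these sets, the radial projection of
$\lambda$ from any $x$ gives mass at most $(M/r_0)^{O(1)}r^{\sigma'}$ to each $r$-ball.
Now use \eqref{convert}.
\end{proof}

\subsection{From the weighted estimate to pinned distances}
We assume Theorem \ref{wt} and prove Theorems \ref{main} and \ref{dimthm}. The
argument is a version of Liu's $L^2$ method \cite{L1}, in the good--bad form of
\cite{GIOW}.

Fix $s\in(d/2,m)$ with $s<\dim E$, and an $s$-dimensional Frostman measure on $E$. If it
charges an $m$-plane, then $E$ meets this plane in a set of dimension greater than
$\frac d2\ge\frac{m+1}2$. The theorem of Peres and Schlag \cite{PS} in $\R^m$ then gives
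$x\in E$ with $|\Delta_x(E)|>0$. Otherwise we restrict the measure to two small balls,
apply a similarity and normalize, and obtain $\nu,\mu$ as in Theorem \ref{wt}. Put
$$
\gamma:=d-s-\beta=1-\frac{m+1}{m+2}(2s-d+1).
$$
Then $\gamma<1$, and $\gamma<0$ exactly when $s>\alpha_d$.

Let $R$ run over the powers of $4^n$ starting from a large $R_0$, and write
$R^-=4^{-n}R$. Let $G_R$ be the complement of $\bigcup_{R_0\le R'\le R}F_{R'}$. By (i),
$\bigcap_RG_R$ has positive measure. Let $\zeta_{x,R}$ be the image of
$$
|x-y|^{-\frac{d-1}2}\,1_{G_R}(x,y)\,d\mu(y)
$$
under $y\mapsto|x-y|$. These measures decrease to a measure $\zeta_x$ supported in
$\Delta_x(E)\cap[\frac12,2]$, which is nonzero for a set of $x$ of positive $\nu$ measure.

Let $P_{\le R}$ be a smooth even cutoff to frequencies $|r|\le2R$, equal to $1$ for
$|r|\le R$. Let $P_R=P_{\le R}-P_{\le R^-}$, with multiplier $\psi(r/R)$. Telescoping
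$P_{\le R}\zeta_{x,R}$ gives, in the sense of distributions,
\begin{equation}\label{tele}
\zeta_x=P_{\le R_0}\zeta_{x,R_0}+\sum_{R>R_0}P_{\le R^-}(\zeta_{x,R}-\zeta_{x,R^-})
+\sum_{R>R_0}P_R\zeta_{x,R}.
\end{equation}
The first sum converges in $L^1$ by monotonicity. For the second, put $z=x-y$ and
\begin{align*}
k^0_{x,y}(t)&:=\frac{|z|^{-\frac{d-1}2}}{2\pi}\int_0^\infty\psi(r/R)e^{ir(|z|-t)}dr,\\
k^K_{x,y}(t)&:=c\int_0^\infty\psi(r/R)\,r^{\frac{d-1}2}e^{-irt}
\int_{S^{d-1}} W_K(x,\omega)e^{irz\cdot\omega}d\omega\,dr .
\end{align*}
Thus $P_R\zeta_{x,R}=2\operatorname{Re}\int1_{G_R}k^0_{x,y}\,d\mu(y)$, and
$\|k^0_{x,y}\|_1\lesssim1$. Let $I=[\frac14,4]$.

By (ii) and integration by parts, the $\omega$-integral can be smoothly restricted to the
$R^{-1/2+\delta}$-cap at $z/|z|$, with negligible error. For fixed $\omega$ the
$r$-integral has $L^1(dt)$ norm $\lesssim R^{(d-1)/2}$. Hence
$\|k^K_{x,y}\|_{L^1(I)}\lesssim R^{(d-1)\delta}$. If $W_K(x,\cdot)=1$ on the cap, we may
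replace $W_K$ by a fixed smooth cutoff, again with negligible error. For the right
constant $c$, stationary phase and Plancherel then give
$\|k^K_{x,y}-k^0_{x,y}\|_{L^1(I)}\lesssim R^{-1/2}$. So by (iii) the function
$$
u_{x,R}:=2\operatorname{Re}\sum_K\int1_{G_R}(x,y)\,k^K_{x,y}\,d\mu_K(y)
$$
satisfies
\begin{equation}\label{L1}
\int\|P_R\zeta_{x,R}-u_{x,R}\|_{L^1(I)}\,d\nu(x)\lesssim R^{-\delta}.
\end{equation}

Each $1_{G_R}(x,\cdot)$ is constant on dyadic $R^{-\eta/2}$-cubes. Let $\mu'$ run over the
restrictions of the $\mu_K$ to these cubes; there are at most $R^{C\eta}$ of them. We apply
Cauchy--Schwarz in $\mu'$, Plancherel in $t$, and (iv) with
$f(\omega)=\widehat{\mu'}(r\omega)$. This gives
\begin{equation}\label{L2}
\int\|u_{x,R}\|_2^2\,d\nu(x)\lesssim R^{-\beta+C\eta}\max_{\mu'}
\int_{|\xi|\le2R}|\widehat{\mu'}(\xi)|^2d\xi\lesssim R^{\gamma+C\eta},
\end{equation}
where the last step is the standard consequence of $\mu'(B(z,r))\le r^s$.

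Given $\gamma'>\gamma$, choose $\eta$ with $\gamma+C\eta<\gamma'$. The function $u_{x,R}$
has Fourier support in $|r|\sim R$. By \eqref{tele}, \eqref{L1} and \eqref{L2}, for
$\nu$-almost every $x$ we have, in the interior of $I$,
$$
\zeta_x\in L^1+H^{-\gamma'/2}.
$$
Fix such an $x$ with $\zeta_x\neq0$. If $s>\alpha_d$ we take $\gamma'=0$. Then $\zeta_x$ is
absolutely continuous, so $|\Delta_x(E)|>0$. The set $\{x\in E:|\Delta_x(E)|=0\}$ is Borel,
because $|\Delta_x(E)|$ is upper semicontinuous in $x$. By what we just proved it has no
compact subset of dimension greater than $\alpha_d$. This gives Theorem \ref{main}.

If $\gamma\ge0$, take $\gamma'\in(\gamma,1)$ and suppose $\dim\Delta_x(E)<1-\gamma'$. Cover
the support of $\zeta_x$ by finitely many intervals $J$ with $\sum|J|^{1-\gamma'}$
arbitrarily small. Let $\varphi$ be the maximum of standard bump functions equal to $1$ on
the $J$. The difference-quotient formula for the Sobolev norm gives
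$\|\varphi\|^2_{H^{\gamma'/2}}\lesssim\sum|J|^{1-\gamma'}$. Also $0\le\varphi\le1$, and its
support has small measure. So $\int\varphi\,d\zeta_x$ is arbitrarily small, a contradiction.
Letting $\gamma'\downarrow\gamma$ and $s\uparrow\alpha$ proves Theorem \ref{dimthm}.

\section{Thin planes and heavy tubes}\label{sec:tubes}

In this section $3\le q\le d$, $\tau:=\lfloor q/2\rfloor$ and $k:=q-\tau\ge2$. The point of
the next proposition is the $k$-th root in \eqref{Theta}.

\begin{proposition}\label{tubes}
The following holds if $\Lambda$ is large and $\e_1$ is small, depending on $d$ and $\eta$.
Let $\e_0\le e_0\le e_1\le\dots\le e_d\le\e_1$. Let $\lambda$ be a measure on $\PP^{q-1}$ of
mass at most $1$ such that
\begin{align}
\lambda(B(v,r))&\le R^{2e_0}r^{\tau-\eta^2}&&\text{for all $v$ and $r$},\label{frost}\\
\lambda(N_{R^{-2e_j}}V)&\le R^{-\Lambda e_{j-1}}&&\text{for all hyperplanes $V$ and }
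1\le j\le d.\label{slab}
\end{align}
Let $R^{-\eta}\le h\le1$, let $\cP$ be an $h$-separated subset of a unit cube in $\R^q$, and put
\begin{equation}\label{Theta}
\Theta:=\Big(\sup_{h\le r\le1}\ \sup_z\ (h/r)^\tau\,\#(\cP\cap B(z,r))\Big)^{1/k}.
\end{equation}
Call $(z,v)\in\cP\times\PP^{q-1}$ \emph{heavy} if more than $H:=R^{2\eta^2}\Theta$ points of
$\cP$ lie within $R^{3\delta}h$ of the line through $z$ with direction $v$. Then
$$
\sum_{z\in\cP}\lambda\{v:(z,v)\text{ is heavy}\}\le R^{-3e_0}\,\#\cP .
$$
\end{proposition}

\begin{proof}
In this proof the constants in $O(\cdot)$ depend only on $d$ and $\eta$. We represent points of
$\PP^{q-1}$ by unit vectors, and write $\Pi_j$ for the span of $v_1,\dots,v_j$, with
$\Pi_0=\{0\}$.

\emph{Step 1: thin planes.} Fix $\tau-\eta^2=t_1>\dots>t_k>t:=\tau-2\eta^2$. We construct sets
$\cG_j$ of $j$-tuples, $1\le j\le k$, each tuple extending one in $\cG_{j-1}$, such that:
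\begin{enumerate}
\item[(a)] the complement of $\cG_j$ has $\lambda^j$ measure $\lesssim R^{-10de_0}$;
\item[(b)] $\dist(v_j,\Pi_{j-1})\ge R^{-O(e_{j-1})}$ on $\cG_j$;
\item[(c)] for $(v_1,\dots,v_{j-1})\in\cG_{j-1}$, restrict $\lambda$ to
$\{v_j:(v_1,\dots,v_j)\in\cG_j\}$ and let $\lambda_j$ be its image in the projective space
$\PP^{q-j}$ of $\Pi_{j-1}^\perp$. Then $\lambda_j(B(v,r))\le M_jr^{t_j}$, where
$M_j=R^{A_je_{j-1}}$ and $10d\le A_j=O(1)$.
\end{enumerate}
For $j=1$ take $\cG_1=\PP^{q-1}$ and use \eqref{frost}.

Suppose $\cG_j$ is given and $j<k$, so that $\tau\le q-j-1$. Put $r_0=R^{-2e_j}$. The
$r_0$-neighborhood of a $\tau$-plane in $\PP^{q-j}$ pulls back into the $r_0$-neighborhood of a
linear subspace of dimension $j+\tau\le q-1$. By \eqref{slab} its $\lambda_j$-mass is at most
$R^{-\Lambda e_{j-1}}\le M_j^{-N}$, if $\Lambda$ is large. Thus Lemma \ref{proj} applies to
$\lambda_j$ with $M=M_j$ and exponents $t_{j+1}<t_j$.

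Declare $(v_1,\dots,v_{j+1})\in\cG_{j+1}$ if both $(v_1,\dots,v_j)$ and
$(v_1,\dots,v_{j-1},v_{j+1})$ lie in $\cG_j$, and the images of $v_j,v_{j+1}$ in $\PP^{q-j}$
satisfy the conclusion of that lemma. Then (a) and (b) hold for $j+1$. Radial projection from
the image of $v_j$ is the quotient map by $\Pi_j$, and $(M_j/r_0)^N=R^{O(e_j)}$. This gives (c).

\emph{Step 2: a fixed vector is rarely near the plane.} For a unit vector $u$ let $p_j(r)$ be the
$\lambda^j$ measure of the tuples in $\cG_j$ with $\dist(u,\Pi_j)\le r$. Suppose that
$\dist(u,\Pi_{j-1})\sim r'\ge r$ and $\dist(u,\Pi_j)\le r$. Then the image of $v_j$ in $\PP^{q-j}$
is within $O(r/r')$ of the image of $u$. By (c),
$$
p_j(r)\lesssim p_{j-1}(r)+\sum_{r\le r'\le1,\ \text{dyadic}}p_{j-1}(2r')\,M_j\,(r/r')^t .
$$
Since $p_0(r)\le r^t$, induction gives
\begin{equation}\label{kauf}
p_k(r)\le R^{O(e_d)}r^t\qquad(r\ge R^{-1}).
\end{equation}

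\emph{Step 3: Loomis--Whitney.} For a $k$-tuple, let $\cP'$ be the set of $z$ such that all $k$
pairs $(z,v_i)$ are heavy. Fix a tuple in $\cG_k$ and complete it by an orthonormal basis of
$\Pi_k^\perp$. By (b) there is $h'=R^{O(e_d)}h$, independent of the tuple, such that vectors of
length at most $R^{3\delta}h$ have coordinates at most $h'$ in this basis. Tile $\R^q$ by the cubes
of side $h'$ in these coordinates. Each tile contains at most $R^{O(e_d)}$ points of $\cP$.

A \emph{slab} is the union of the tiles with given last $\tau$ indices. For a slab $S$, let $n_S$ be
the number of points of $\cP$ in $S$ and the adjacent slabs. If a row of tiles parallel to $v_i$
meets $\cP'$, then this row and the adjacent rows contain more than $H$ points of $\cP$. So, for each
$i$, only $O(n_S/H)$ rows of $S$ parallel to $v_i$ meet $\cP'$. The Loomis--Whitney inequality in
$\mathbb Z^k$ yields
$$
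\#(\cP'\cap S)\le R^{O(e_d)}(n_S/H)^{\frac k{k-1}}
=R^{O(e_d)}\,n_S\,(n_S/H^k)^{\frac1{k-1}} .
$$
Hence the slabs with $n_S\le R^{-\eta^2}H^k$ contain in total at most $R^{-\eta^2/d}\#\cP$ points of
$\cP'$, if $\e_1$ is small.

Let $n(z)$ be the number of $z'\in\cP$ with $\dist(z'-z,\Pi_k)\le Ch'$. If $z$ lies in any other slab,
then $n(z)>R^{-\eta^2}H^k\ge R^{3\eta^2}\Theta^k$. On the other hand, \eqref{kauf} gives
$$
\int_{\cG_k}n(z)\,d\lambda^k\le R^{O(e_d)}\sum_{h\le r\lesssim1,\ \text{dyadic}}
(h/r)^t\,\#(\cP\cap B(z,r))\le R^{\eta^2}\Theta^k,
$$
because $(r/h)^{2\eta^2}\lesssim R^{2\eta^3}$. By Markov's inequality and (a),
$$
\sum_{z\in\cP}\lambda\{v:(z,v)\text{ is heavy}\}^k=\int\#\cP'\,d\lambda^k
\lesssim\big(R^{-\eta^2/d}+R^{-10de_0}\big)\#\cP\lesssim R^{-10de_0}\#\cP .
$$
H\"older's inequality finishes the proof, since $k\le d$.
\end{proof}

\section{Decomposition into convex pieces}\label{sec:convex}

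We now arrange hypothesis \eqref{slab}. The argument is a relative of Wolff's two-ends reduction
\cite{W95}, carried out at several thicknesses at once.

\begin{lemma}\label{pigeon}
Let $L\ge0$ be an integer, $\Lambda\ge1$ and $\e_1,V>0$. There is $\e_0\in(0,\e_1]$ with the following
property. If $\Psi$ is nondecreasing, $\Psi(v_0)\le\e_0$ and $\Psi(v_0+V)>\Lambda\e_1$, then there are
$v\ge v_0$ and $\e_0\le e_0\le\dots\le e_L\le\e_1$ such that
$$
\Psi(v)\le e_0,\qquad\Psi(v+e_j)>\Lambda e_{j-1}\quad(1\le j\le L).
$$
\end{lemma}

\begin{proof}
For $L=0$ take $v=v_0$ and $\e_0=e_0=\e_1$. For $L\ge1$ put $I=\lceil V/\e_1\rceil$, $v_i=v_0+i\e_1$ and
$p_I=\e_1$. Going downwards, let $p_i$ be the number given by the case $L-1$ with $(p_{i+1}/\Lambda,\e_1)$
in place of $(\e_1,V)$. Set $\e_0=p_0$. For some $i<I$ we have $\Psi(v_i)\le p_i$ and
$\Psi(v_{i+1})>p_{i+1}$. The case $L-1$ gives $v\ge v_i$ and
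$p_i\le e_0\le\dots\le e_{L-1}\le p_{i+1}/\Lambda$. With $e_L=\e_1$ we get
$\Psi(v+e_L)\ge\Psi(v_{i+1})>\Lambda e_{L-1}$.
\end{proof}

From now on $\e_0$ is given by this lemma with $L=V=d$, and $\rho_*:=R^{-1/2+\delta}$.

\begin{lemma}\label{pieces}
We can write $\mu=\mu_0+\sum_K\mu_K$, where $\mu_0(Y)\le R^{-\e_0}$ and the sum has at most $2R^{\e_1}$
terms. Each $\mu_K$ is carried by a convex set $K\subset B(0,2c_d)$ containing a ball of radius $\rho_*$.
There are numbers $\e_0\le e_0\le\dots\le e_d\le\e_1$, depending on $K$, such that
$\mu_K(K)\ge\frac12R^{-e_0}$ and
\begin{equation}\label{nonconc}
\mu_K\{|L|\le R^{-3e_j/2}\}\le R^{-\Lambda e_{j-1}}\qquad(1\le j\le d)
\end{equation}
for every affine function $L$ with oscillation $\gtrsim1$ on $K$ and $|\nabla L|\lesssim R^{1/2-\eta}$.
\end{lemma}

\begin{proof}
We remove pieces one at a time, as long as the remaining measure $\mu'$ has mass greater than
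$R^{-\e_0}$. Let $R^{-\Psi(v)}$ be the supremum of $\mu'(K_0)$ over convex $K_0\subset Y$ with
$|N_{\rho_*}K_0|\le R^{-v}$, or $0$ if there is none. Then $\Psi(0)\le\e_0$ and $\Psi(d)=\infty$. Take $v$
and $e_j$ from Lemma \ref{pigeon}. Choose $K_0$ such that $\mu'(K_0)\ge\frac12R^{-e_0}$ and
$K:=N_{\rho_*}K_0$ has volume at most $R^{-v}$. Put $\mu_K=\mu'|_{K_0}$.

The $\rho_*$-neighborhood of $K_0\cap\{|L|\le R^{-3e_j/2}\}$ lies in $K\cap\{|L|\le2R^{-3e_j/2}\}$. By
convexity its volume is $\lesssim R^{-3e_j/2}|K|$, hence at most $R^{-v-e_j}$. So \eqref{nonconc} follows
from $\Psi(v+e_j)>\Lambda e_{j-1}$.
\end{proof}

Next we group the pins according to the direction in which they see $K$. Write $x=(x',x_d)$ and
$$
\omega(\xi):=(\xi,\sqrt{1-|\xi|^2}),\qquad p(\xi):=\xi/\sqrt{1-|\xi|^2}.
$$

\begin{lemma}\label{boxes}
Fix $K$. There is a finite Borel partition $X=\bigcup_jX_j$, and for each $j$ there are orthonormal
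coordinates centered in $K$ and dyadic numbers $c_d\gtrsim\rho_1\ge\dots\ge\rho_{d-1}\ge\rho_*$, such that:
\begin{enumerate}
\item[(a)] the projection of $K-K$ to the first $d-1$ coordinates lies in $\prod_i[-\rho_i,\rho_i]$ and
contains a fixed multiple of this box;
\item[(b)] $|x_i|\lesssim\rho_i$ for $i<d$, and $\frac12\le x_d\le2$, for $x\in X_j$;
\item[(c)] for a given $C=C(d)$, the subsets $\{\omega(\xi):|\xi_i|\le C\rho_i\}$ of the sphere have bounded
overlap as $j$ varies, provided $c_d$ is small.
\end{enumerate}
All constants here depend only on $d$.
\end{lemma}

\begin{proof}
For a unit vector $\omega$ and $t\lesssim1$, let $U(\omega,t)$ be the set of unit vectors $u\omega+tv$ with
$u>0$ and $v\in K-K$. Necessarily $\frac12\le u\le2$. So $\omega'\in U(\omega,t)$ implies
$$
\omega\in U(\omega',2t),\qquad U(\omega',t')\subset U(\omega,2t+t').
$$
The orthogonal projection to $\omega^\perp$ maps $U(\omega,t)$ onto $t$ times the projection of $K-K$. Hence
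$|U(\omega,t)|\sim t^{d-1}|U(\omega,1)|$.

Choose a maximal family $\{\omega_j\}$ with the $U(\omega_j,1)$ disjoint. The sets $U(\omega_j,4)$ cover the
sphere. If $\omega\in U(\omega_j,t)$, then $U(\omega_j,1)\subset U(\omega,4t+1)$ and
$U(\omega,1)\subset U(\omega_j,2t+1)$. Comparing measures, the sets $U(\omega_j,t)$ have bounded overlap. Fix
$y_K\in K$ as origin, and assign $x$ to a $j$ with $\frac{x-y_K}{|x-y_K|}\in U(\omega_j,4)$. Take $\omega_j$ as
the last axis, and choose the other axes and the $\rho_i$ by John's theorem.
\end{proof}

For $x\in X_j$ and $y\in K$, let $\xi(x,y)$ be defined by $\omega(\xi(x,y))=\frac{x-y}{|x-y|}$. Put
$p(x,y):=p(\xi(x,y))=\frac{x'-y'}{x_d-y_d}$. There is $C_1=C_1(d)\ge1$ with
\begin{equation}\label{slopes}
|\xi_i(x,y)|\le|p_i(x,y)|\le C_1\rho_i .
\end{equation}

Call $(K,j)$ \emph{flat} if $\rho_m\le\rho:=R^{-\eta/2}$. In this case $X_j\cup K$ lies within $O(\rho)$ of an
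$m$-plane. Let $F_R$ be the union of all products of a dyadic $\rho$-cube meeting $X_j$ and a dyadic $\rho$-cube
meeting $K$, over all flat $(K,j)$. For fixed $x$ and $K$, the corresponding directions $\pi_xy$ are covered by
$O(\rho^{-(m-1)})$ balls of radius $\rho$. With $G$ from Corollary \ref{light}(a), we get
$$
(\nu\times\mu)(F_R\cap G)\lesssim R^{\e_1}\rho^{\sigma_0-m+1}.
$$
This proves Theorem \ref{wt}(i).

\section{The weighted extension estimate: proof of Theorem \ref{wt}}\label{sec:wt}

We set $W_0=0$ for the piece $\mu_0$, and $W_K(x,\cdot)=0$ for $x\in X_j$ if $(K,j)$ is flat. Until Subsection
\ref{sec:sum} we fix a pair $(K,j)$ which is not flat, use its coordinates, and write $\nu'=\nu|_{X_j}$. From now
on \emph{light} means $(R^{\e_0},\lfloor d/2\rfloor-\eta^2)$-light for $\mu$.

\subsection{Cells and profiles}
Let $\A=\{0,\frac1n,\dots,1\}$. The letters $a,b,c$ denote points of $\A$. For $i<d$ define
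$$
l_i(a):=\max\Big(R^{-a}\rho_i,\frac1{R\rho_i}\Big),\qquad
w_i(a):=\frac1{R\,l_i(a)}=\min\Big(\rho_i,\frac{R^{a-1}}{\rho_i}\Big),
$$
and put $\Gamma(a):=\prod_{i<d}\min(\rho_i,R^{(a-1)/2})$. Note that $w_i(a)\le R^{(a-1)/2}$. An \emph{$a$-cell} is
a dyadic box with sides $l_1(a),\dots,l_{d-1}(a),R^{-a}$. Cells are nested. We write $Q_a(x)$ for the $a$-cell
containing $x$, and $x_Q$ for the center of $Q$.

Discard the $x\in X_j$ for which $\nu'(Q_{a+1/n}(x))\le R^{-(d+1)/n}\nu'(Q_a(x))$ for some $a$, and set
$W_K(x,\cdot)=0$ for them. An $a$-cell has at most $R^{d/n}$ children, so the discarded mass is at most
$nR^{-1/n}\nu(X_j)$. Sort the remaining points by their $0$-cell and by the dyadic sizes of the numbers
$\nu'(Q_a(x))$. This gives $\lesssim(\log R)^n$ classes.

Fix a class $Z$, and call a cell \emph{occupied} if it meets $Z$. Define functions $f,g$ on $\A$ by
$$
\nu'(Q_a(x))\sim R^{-f(a)}\quad(x\in Z),\qquad
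R^{-f(a)}\Gamma(a)=R^{-\frac{d-1}2-g(a)} .
$$
For $c\le b$, a $c$-cell contains $\lesssim R^{f(b)-f(c)}$ occupied $b$-cells. Moreover
\begin{equation}\label{g}
|g(a+\tfrac1n)-g(a)|\le C/n,\qquad g(a)\ge\kappa a-1/n .
\end{equation}
For the second inequality, cover an $a$-cell by $\lesssim\prod_i\max(1,R^{a-1}/\rho_i)$ balls of radius $R^{-a}$.
The product of this number with $\Gamma(a)$ is $\lesssim R^{(a-1)(d-1)/2}$, and each ball has mass at most $R^{-sa}$.

Let $a<b$, and let $Q,Q'$ be occupied $b$-cells in the same $a$-cell. Write
\begin{equation}\label{zt}
z=x_Q-x_{Q'},\qquad t=|z_d|+R^{-b}.
\end{equation}
Note that $|z_d|\sim t$ unless $z_d=0$. We say that $Q'$ is \emph{aligned} with $(Q,p)$, where $p\in\R^{d-1}$, if
$$
|z_i-z_dp_i|\le R^{2\delta}\big(l_i(b)+t\,w_i(b)\big)\qquad\text{for all }i<d .
$$
Define
$$
S_{a,b}(Q,p):=\sum_{Q'\text{ aligned}}\ \prod_{i<d}\min\Big(1,\frac{(Rt)^{-1/2}}{w_i(b)}\Big),
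\qquad D(a,b):=g(b)-\min_{a\le c\le b}g(c).
$$
We will see that $S_{a,b}$ is the loss in passing from $b$-cells to $a$-cells. The next two subsections bound it for
most pairs $(x,y)$.

\subsection{The long step}

\begin{lemma}\label{long}
Let $a<b$ and $x\in Z$. The $y\in K$ for which $(x,y)$ is light and
$S_{a,b}(Q_b(x),p(x,y))>R^{D(a,b)+C\eta^2}$ have $\mu$-measure at most $R^{-\eta^2}$.
\end{lemma}

\begin{proof}
Write $Q=Q_b(x)$, $l_i=l_i(b)$, $w_i=w_i(b)$. Fix $Q'$, and put $u=R^{b-1}$, $v=R^{-b}/t$ and $r=\max(u,v)$. Then
$uv=(Rt)^{-1}$ and $R^{-1/2}\lesssim r\le1$. By \eqref{slopes}, alignment confines $p(x,y)$ to a box with sides
$O(R^{2\delta}d_i)$, where $d_i=\min(\rho_i,l_i/t+w_i)$. Cover this box by $r$-balls. Since
$\lfloor d/2\rfloor\ge\frac{d-1}2$, the light $y$ for which $Q'$ is aligned have mass
$$
\lesssim R^{C\eta^2}\prod_{i<d}\max(r^{1/2},d_ir^{-1/2}).
$$
We claim that for each $i$,
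\begin{equation}\label{factor}
\max(r^{1/2},d_ir^{-1/2})\,\min\Big(1,\frac{(Rt)^{-1/2}}{w_i}\Big)
\lesssim\frac{\min(\rho_i,(Rt)^{-1/2})}{\min(\rho_i,u^{1/2})}.
\end{equation}
If $\rho_i\le u^{1/2}$, then $w_i=\rho_i$. The first factor is at most $1$ and the second equals the right side. If
$\rho_i>u^{1/2}$, put $u_i=u/\rho_i^2\ge u$. Then $d_i\le\rho_i(v+u_i)$, so the first factor is
$\lesssim\max(v,u_i)^{1/2}$. The second factor is $\min(1,(v/u_i)^{1/2})$, and the right side is $v^{1/2}$. This
proves \eqref{factor}.

Let $c\in[a,b]$ be the largest point of $\A$ with $t\le2R^{-c}$. By \eqref{factor}, the integral over light $y$ of the
term $Q'$ in $S_{a,b}$ is $\lesssim R^{C\eta^2}\Gamma(c)/\Gamma(b)$. If $Q'$ is aligned for some $y$, then
$|z_i|\lesssim R^{2\delta}l_i(c)$. So for a given $c$ there are $\lesssim R^{C\delta+f(b)-f(c)}$ relevant cells $Q'$.
The integral of $S_{a,b}$ is therefore $\lesssim R^{C\eta^2}\sum_cR^{g(b)-g(c)}$, and Markov's inequality applies.
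\end{proof}

\subsection{The short step}
Define $a_i$ by $\rho_i^2=R^{a_i-1}$. An interval $J=[\iota\eta,(\iota+1)\eta]$, $\iota\in\mathbb Z$, is \emph{regular}
if $J\subset[\eta,1-2\eta]$ and no $a_i$ lies in $(\iota\eta,(\iota+2)\eta)$. All but $C$ of the intervals in $[0,1]$
are regular.

\begin{lemma}\label{short}
Let $a<b$ lie in one regular interval. The light pairs $(x,y)\in Z\times K$ with
$S_{a,b}(Q_b(x),p(x,y))>R^{\theta D(a,b)+C\eta^2}$ have $\nu\times\mu_K$ measure
$\lesssim R^{-2\e_0}\nu(X_j)\mu_K(K)$.
\end{lemma}

\begin{proof}
Call $i$ \emph{active} if $a_i\ge(\iota+2)\eta$, and let $1,\dots,q-1$ be the active indices. Since $(K,j)$ is not
flat, $a_m\ge1-\eta$, so $q\ge m+1$. For $c\in[a,b]$ we have
\begin{align*}
&l_i(c)=R^{-c}\rho_i,\quad R^{-a}w_i(b)\le l_i(b),\quad\rho_i\ge R^{-1/2+\eta}&&(i\text{ active}),\\
&l_i(c)=1/(R\rho_i),\quad\rho_i\le R^{-\eta}&&(i\text{ inactive}),
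\end{align*}
and consequently
\begin{equation}\label{gq}
g(b)-g(c)=f(b)-f(c)-\tfrac{q-1}2(b-c).
\end{equation}

Fix an occupied $a$-cell $Q_0$ and a point $x^*\in Z\cap Q_0$. The map
$$
z\mapsto R^a(z_1/\rho_1,\dots,z_{q-1}/\rho_{q-1},z_d)
$$
sends the centers of the occupied $b$-cells in $Q_0$ injectively onto an $h$-separated subset $\cP$ of a unit cube,
where $h=R^{a-b}\ge R^{-\eta}$. Let $v(x,y)=(p_1/\rho_1,\dots,p_{q-1}/\rho_{q-1},1)$, with $p=p(x,y)$. Then
$S_{a,b}(Q,p(x,y))$ is at most the number of points of $\cP$ within $O(R^{2\delta}h)$ of the line through the image of
$x_Q$ with direction $v(x,y)$. For $x\in Z\cap Q_0$ we have $v(x,y)=v(x^*,y)+O(R^{-\eta})$.

Let $Y^*$ be the set of $y$ such that
$(\pi_{x^*}\mu)(B(\pi_{x^*}y,r))\le CR^{\e_0}r^{\lfloor d/2\rfloor-\eta^2}$ for all $r\ge R^{-\eta}$. Since $Q_0$ has
diameter $O(R^{-\eta})$, this set contains every $y$ for which $(x,y)$ is light for some $x\in Z\cap Q_0$. Let $\lambda$
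be the image of $\mu_K|_{Y^*}$ under $v(x^*,\cdot)$, convolved in the first $q-1$ coordinates with the uniform
probability measure on a cube of side $R^{-\eta}$. We check the hypotheses of Proposition \ref{tubes}.

The inactive slopes are $O(R^{-\eta})$. So if $v(x^*,y)$ lies in a ball of radius $r\ge R^{-\eta}$, then $\pi_{x^*}y$
lies in a ball of radius $O(r)$. As $\tau\le\lfloor d/2\rfloor$, this gives \eqref{frost} for $r\ge R^{-\eta}$. Smaller
$r$ are covered by the convolution.

By \eqref{slopes}, a hyperplane passing near the support of $\lambda$ has the form $\sum_{i<q}\phi_iv_i=\phi_0v_q$ with
$\sum_{i<q}\phi_i^2=1$ and $|\phi_0|\le C(d)$. If $v(x^*,y)$ is within $r$ of it, then $|L(y)|\lesssim r$, where
$$
L(y)=\sum_{i<q}\phi_i\frac{x^*_i-y_i}{\rho_i}-\phi_0(x_d^*-y_d).
$$
By Lemma \ref{boxes}(a), the oscillation of the sum on $K$ is bounded below in terms of $d$. That of the last term is
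$O(c_d)$. So for small $c_d$ the bound \eqref{nonconc} applies to $L$, and gives \eqref{slab}.

It remains to bound $\Theta$. For $c\in[a,b]$ put $\ell=b-c$ and $F=\min(f(b)-f(c),q\ell)$. A ball of radius $R^{a-c}$
contains $\lesssim R^F$ points of $\cP$. Since $k\le\frac{q+1}2$ and $F\le q\ell$, \eqref{gq} gives
$$
\frac{F-\tau\ell}k=\ell-\frac{q\ell-F}k\le\ell-\frac{2(q\ell-F)}{q+1}
=\frac2{q+1}\Big(F-\frac{q-1}2\ell\Big)\le\theta D(a,b).
$$
Thus $\Theta\le R^{\theta D(a,b)+C\eta^2}$. If $(x,y)$ is one of the pairs in the statement, with $x\in Q\subset Q_0$,
then the image of $x_Q$ forms a heavy pair with every direction within $O(R^{-\eta})$ of $v(x^*,y)$. By Proposition
\ref{tubes}, these pairs have measure
$$
\lesssim R^{-f(b)}R^{-3e_0}\#\cP\lesssim R^{-3e_0}\nu'(Q_0).
$$
Sum over $Q_0$ and use $\mu_K(K)\ge\frac12R^{-e_0}$.
\end{proof}

\subsection{The choice of scales}
Put $\cost(a,b):=\theta D(a,b)$ if $a,b$ lie in one regular interval, and $\cost(a,b):=D(a,b)$ otherwise.

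\begin{lemma}\label{chain}
There are points $0=b_0<b_1<\dots<b_L=1$ of $\A$, with $L\le C/\eta$, such that
$$
\sum_{l=1}^L\cost(b_{l-1},b_l)\le g(1)-(1-\theta)\kappa+C\eta .
$$
\end{lemma}

\begin{proof}
For $0\le\iota\le1/\eta$ put $y_\iota=\min(\kappa,\min_{a\ge\iota\eta}g(a))$. This sequence is nondecreasing. By
\eqref{g}, $y_0\ge-1/n$ and $y_{1/\eta}\ge\kappa-1/n$. Let $c_\iota\le\iota\eta$ be the smallest point such that
$g\ge y_\iota$ on $[c_\iota,1]$. Then $c_0=0$.

If $y_{\iota+1}=y_\iota$, then $c_{\iota+1}=c_\iota$. Otherwise $g(a)=y_\iota$ for some $a\in[\iota\eta,(\iota+1)\eta)$,
and $c_\iota\le a<c_{\iota+1}\le(\iota+1)\eta$. We move from $c_\iota$ to $a$, and then to $c_{\iota+1}$. The first step
is free, since $D(c_\iota,a)=0$. By the minimality of $c_{\iota+1}$ and \eqref{g},
$$
D(a,c_{\iota+1})\le y_{\iota+1}-y_\iota+C/n .
$$
So the second step costs at most $\theta(y_{\iota+1}-y_\iota)+C/n$ if the interval is regular, and at most $C\eta$ in any
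case. Finally we move from $c_{1/\eta}$ to $1$, at cost at most $g(1)-y_{1/\eta}$. Omit the trivial steps and add up,
recalling that $1/(n\eta)=\eta$.
\end{proof}

We can now define $W_K$ on $Z$. Let $(a,b)=(b_{l-1},b_l)$ be a step of this chain, and let $Q$ be an occupied $b$-cell.
With $C$ as in Lemmas \ref{long} and \ref{short}, put
$$
\Omega_Q:=\{\xi:\ |\xi_i|\le C_1\rho_i,\ \ S_{a,b}(Q,p(\xi))\le R^{\cost(a,b)+C\eta^2}\}.
$$
Let $\tilde w_i=\max(w_i(b),R^{-1/2})$ and $T=\prod_i[-\tilde w_i,\tilde w_i]$. By convolution, choose
$0\le W_Q\le1$, equal to $1$ on $\Omega_Q+2R^\delta T$ and supported in $\Omega_Q+4R^\delta T$, with
$|\partial^\alpha W_Q|\lesssim\tilde w^{-\alpha}$. Let $0\le\chi\le1$ be a standard bump function, equal to $1$ for
$|\xi_i|\le2C_1\rho_i$ and supported in $|\xi_i|\le4C_1\rho_i$. For $x\in Z$ set
$$
W_K(x,\omega(\xi)):=\chi(\xi)\prod_{l=1}^LW_{Q_{b_l}(x)}(\xi),
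$$
and extend by zero to the rest of the sphere.

\subsection{The $L^2$ estimate}
Let $r\sim R$ and $\|\varphi\|_{L^2(\nu|_Z)}=1$. For an occupied $b_l$-cell $Q$ define
$$
A_Q(\xi):=\chi(\xi)\int_{Q\cap Z}\varphi(x)\,e^{ir(x-x_Q)\cdot\omega(\xi)}
\prod_{l'>l}W_{Q_{b_{l'}}(x)}(\xi)\,d\nu(x).
$$

\begin{lemma}\label{step}
Let $(a,b)$ be a step of the chain and $Q_0$ an occupied $a$-cell. Up to a negligible error,
$$
\|A_{Q_0}\|_2^2\lesssim R^{\cost(a,b)+C\eta^2}\sum_Q\|A_Q\|_2^2,
$$
where $Q$ runs over the occupied $b$-cells in $Q_0$.
\end{lemma}

\begin{proof}
Write $l_i=l_i(b)$, $w_i=w_i(b)$ and $F_Q=W_QA_Q$, so that
$$
|A_{Q_0}|=\Big|\sum_QF_Q\,e^{irx_Q\cdot\omega(\xi)}\Big| .
$$
We have $Rl_iw_i=1$, $R^{1-b}\rho_iw_i\le1$ and $R^{1-b}w_iw_{i'}\le1$. Hence for $x\in Q$ all derivatives of positive
order of $r(x-x_Q)\cdot\omega(\xi)$, taken in the variables $\xi_i/w_i$, are bounded on $|\xi_i|\lesssim\rho_i$. The
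cutoffs are smooth at the scales $w_i$, since $w_i(\cdot)$ is nondecreasing. Therefore
$|\partial^\alpha F_Q|\lesssim w^{-\alpha}$.

Take a grid of boxes $B$ with sides $w_i$, and adapted functions $\psi_B$ supported in $2B$ with $\sum\psi_B^2=1$. Let
$\tilde\psi_B$ be an adapted function equal to $1$ on $2B$ and supported in $3B$. Write $\psi_BF_Q$ as $\tilde\psi_B$
times its Fourier series on $4B$. The modes with index larger than $R^\delta$ are negligible. Treating the other modes
one at a time loses a factor $R^{C\delta}$. By Parseval and Schur's test, it now suffices to prove
\begin{equation}\label{schur}
\sum_{Q'}|I(Q,Q')|\lesssim R^{\cost(a,b)+C\eta^2}|B|,\qquad
I(Q,Q'):=\int\tilde\psi_B^2\,e^{irz\cdot\omega(\xi)}d\xi,
\end{equation}
whenever $\psi_BF_Q\ne0$. Here $z$ and $t$ are as in \eqref{zt}.

Split $\tilde\psi_B^2$ smoothly into pieces on boxes with sides $w_i'=\min(w_i,(Rt)^{-1/2})$. After rescaling such a box
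to unit size, the derivatives of the phase of order at least two are bounded. The unscaled first derivatives are
$r(z_i-z_dp_i(\xi))$. So a piece contributes negligibly unless, throughout its support and for all $i$,
\begin{equation}\label{stat}
|z_i-z_dp_i(\xi)|\lesssim\frac{R^\delta}{Rw_i'}=R^\delta\max\big(l_i,(t/R)^{1/2}\big).
\end{equation}
If $w_i'<w_i$ for some $i$, then $t>R^{-b}$, so $|z_d|\sim t$. For each such $i$, \eqref{stat} confines $p_i(\xi)$ to an
interval of length $O(R^\delta(Rt)^{-1/2})$. The map $p$ is the gradient of the uniformly convex function
$-\sqrt{1-|\xi|^2}$. So, once the other coordinates of $\xi$ are fixed, these coordinates lie in a ball of radius
$O(R^\delta(Rt)^{-1/2})$. Up to a negligible error we obtain
$$
|I(Q,Q')|\lesssim R^{C\delta}\prod_iw_i'=R^{C\delta}|B|\prod_i\min\Big(1,\frac{(Rt)^{-1/2}}{w_i}\Big).
$$

Since $\psi_BF_Q\neq0$, there is $\xi^0\in\Omega_Q$ with $3B\subset\xi^0+CR^\delta T$. We have
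$|\partial_{i'}p_i|\lesssim1_{i=i'}+\rho_i\rho_{i'}$ and $\rho_i\rho_{i'}\tilde w_{i'}\le\tilde w_i$. Hence
$|p_i(\xi)-p_i(\xi^0)|\lesssim R^\delta\tilde w_i$ on $3B$. Also
$$
tR^{-1/2}\lesssim(t/R)^{1/2}=(l_i\cdot tw_i)^{1/2}\le l_i+tw_i .
$$
Thus, if \eqref{stat} holds somewhere on $3B$, then $Q'$ is aligned with $(Q,p(\xi^0))$. The sum in \eqref{schur} is
therefore $\lesssim R^{C\delta}|B|\,S_{a,b}(Q,p(\xi^0))$, and \eqref{schur} follows from the definition of $\Omega_Q$.
\end{proof}

\subsection{Summary}\label{sec:sum}
For the $1$-cells, Cauchy--Schwarz gives
$$
\sum_Q\|A_Q\|_2^2\lesssim R^{-f(1)}\prod_i\rho_i=R^{-\frac{d-1}2-g(1)}.
$$
Apply Lemma \ref{step} along the chain of Lemma \ref{chain}. For the $0$-cell $Q$ containing $Z$ we find
$$
\|A_Q\|_2^2\lesssim R^{-\frac{d-1}2-(1-\theta)\kappa+C\eta}=R^{-\beta+C\eta}.
$$
By duality, the part of the integral in (iv) over $Z$ is at most a constant times $R^{-\beta+C\eta}$ times the squared
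$L^2$ norm of the input function on $\{\omega(\xi):|\xi_i|\le4C_1\rho_i\}$. Summing over the classes, and over $j$ by
Lemma \ref{boxes}(c), proves (iv).

Property (ii) holds because $\tilde w_i,\rho_i\ge R^{-1/2}$ and $c_d$ is small.

For (iii), let $x\in Z$ and $y\in K$. If $\xi(x,y)\in\Omega_{Q_{b_l}(x)}$ for all $l$, then $W_K(x,\cdot)=1$ on the
required cap; here we use $\rho_i\ge\rho_*$. Pairs coming from a flat $(K,j)$ lie in $F_R$. So
$\sum_K(\nu\times\mu_K)(B_K)$ is bounded by the contributions of $\mu_0$, the discarded $x$, the pairs which are not
light, and the exceptional pairs of Lemmas \ref{long} and \ref{short}. In this order they are
$$
\lesssim R^{-\e_0}+R^{-1/n}+R^{-c\e_0}+R^{\e_1-\eta^2}+(\log R)^nR^{-2\e_0},
$$
where $c$ comes from Corollary \ref{light}(b). Since $\delta$ is chosen last, the total is at most $R^{-2d\delta}$. This
completes the proof of Theorem \ref{wt}.

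\subsection{The role of each tool, and the remaining gap}\label{sec:gap}
A single long step from $0$ to $1$ gives the exponent $\frac{d-1}2$ in place of $\beta$, and hence only the threshold
$\frac{d+1}2$. The function of the long steps is to cross, at no cost, the intervals on which $g$ rises and then falls
back. The net rise of $g$ up to the level $\kappa$ is paid for in short steps, where Proposition \ref{tubes} reduces the
price from $\kappa$ to $\theta\kappa$.

Conjecture \ref{conj} would follow if this loss vanished as $s\downarrow d/2$. It tends instead to $1/(m+2)$, and we have
not been able to remove it. For $d=3,4$ our exponent is $\beta=s-1+\frac{2(d-s)}{d+1}$. This is the exponent in the example
of \cite{BBCRV} for the paraboloid. The agreement suggests, but does not prove, that further progress in these dimensions
requires either averaging in the radius $r$ or an argument that distinguishes the sphere from the paraboloid. For $d\ge5$
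there is an additional loss, caused by convex pieces $K$ that are thin in several directions, for which $q<d$ in Lemma
\ref{short}.

\end{document}
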